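\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{section}{part}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\pos}{pos}

\title{Amenability implies disc embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every amenable group is good in the sense of Freedman. The disc embedding theorem, topological surgery in dimension four, and the five-dimensional $s$-cobordism theorem therefore hold for all amenable fundamental groups. They were known for the groups assembled from groups of subexponential growth by extensions and direct limits, a class that omits some finitely presented amenable groups.

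Goodness is a statement about link maps: a capped grope must contain an immersed disc whose lifts to a given covering space are pairwise disjoint. We reduce this to orienting a regular tree, with no sinks, by a rule that looks only a bounded distance away. The translates of a F{\o}lner set find such an orientation by majority vote, except near places where the tree visits a group element twice. Those places can be repaired at the cost of self-intersections alone.

A single F{\o}lner set of fixed quality is enough, so the proof also gives a criterion that applies in arbitrary groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Main results and outlines of proofs}

\section{Link maps, good groups, and disc embedding}

A \emph{link map} is a map under which different components of the source have disjoint images. Covering spaces give examples with infinitely many components. Let $N$ be a connected $4$-manifold, let $\varphi\colon\pi_1(N)\to\Gamma$ be a homomorphism, and let $\wt N\to N$ be the associated covering with deck group $\Gamma$. An immersed disc in $N$ has one lift for each element of $\Gamma$. These lifts form a link map $\Gamma\times D^2\to\wt N$ exactly when $\varphi$ kills every double point loop of the disc.

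Borodzik, Powell, and Teichner \cite{BPT} showed that link concordance implies link homotopy in codimension at least two. Their method is an exchange, in which an obstruction is removed and the price is paid in self-intersections of single components. We study this exchange for discs in dimension four, when a group permutes the components and the construction has to be equivariant. This is the step of Freedman's theory that restricts the fundamental group, and it is recorded in the following definition \cite[Chapter~12]{DET}. Capped gropes are reviewed in Section~\ref{sec:gropes}.

\begin{definition}\label{def:good}
A group $\Gamma$ is \emph{good} if the following holds. Let $N$ be a thickened disc-like capped grope of height $1.5$, with plumbings among its caps, and let $\varphi\colon\pi_1(N)\to\Gamma$ be a homomorphism. Then the framed attaching circle of $N$ bounds a framed immersed disc in $N$ whose double point loops lie in $\ker\varphi$.
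\end{definition}

Freedman proved the disc embedding theorem for simply connected manifolds \cite{Fr82}, and then for elementary amenable fundamental groups \cite{Fr84,FQ}. Using link homotopy, Freedman and Teichner \cite{FT} showed that groups of subexponential growth are good. Krushkal and Quinn \cite{KQ} gave a second proof, and the appendix to their paper corrects the first. Good groups are closed under subgroups, quotients, extensions, and direct limits. Let $SG$ be the class generated from the groups of subexponential growth by these operations. To our knowledge, no group outside $SG$ was known to be good.

All groups in $SG$ are amenable, and when \cite{FT} was written no other amenable groups were known. Bartholdi and Vir\'ag \cite{BV} later found some, including finitely presented ones. It has remained open whether amenability suffices. We show that it does.

\begin{theorem}\label{thm:main}
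Every amenable group is good.
\end{theorem}

The three main theorems of topological $4$-manifold theory follow.

\begin{corollary}\label{cor:main}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Disc embedding.} Let $M$ be a connected topological $4$-manifold with amenable fundamental group. Let $f_1,\dots,f_k$ be generically immersed discs with disjointly embedded boundaries in $\partial M$. Suppose that there are framed generically immersed spheres $g_1,\dots,g_k$ with
\[
\lambda(f_i,g_j)=\delta_{ij},\qquad \lambda(g_i,g_j)=0,\qquad \mu(g_i)=0.
\]
Then there are pairwise disjoint locally flat embedded discs with the same framed boundaries as the $f_i$. They have geometrically dual spheres homotopic to the $g_i$.
\item \emph{Surgery.} Consider a degree one normal map from a compact topological $4$-manifold to a finite simple Poincar\'e pair with amenable fundamental group, which is a simple homotopy equivalence on the boundary. If its obstruction in $L_4^s$ vanishes, then it is normally bordant rel.\ boundary to a simple homotopy equivalence.
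\item \emph{$s$-cobordism.} Every topological $s$-cobordism between closed $4$-manifolds with amenable fundamental group is homeomorphic to a product.
\end{enumerate}
\end{corollary}

A counterexample to disc embedding for unrestricted fundamental groups was recently announced in \cite{OAI}. It implies that no good group contains a nonabelian free group; see Remark~\ref{rem:free}. Granting it, we have
\[
\text{amenable}\ \Longrightarrow\ \text{good}\ \Longrightarrow\ \text{no nonabelian free subgroup}.
\]
The only groups left undecided are then the nonamenable groups without nonabelian free subgroups. We do not know whether any of these is good. Our proofs do not use \cite{OAI}.

\section{F{\o}lner sets give link maps}

Theorem~\ref{thm:main} is a consequence of a smooth statement that makes no assumption on the group. The \emph{shape} of a capped grope is the binary tree that records how its stages are attached. The shape has $3$ leaves for height $1.5$, and $2^h$ leaves for height $h$. Once the grope is lifted to a covering, each ordered double point of its caps has a \emph{label} in the deck group, namely the image of its double point loop.

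\begin{theorem}[F{\o}lner Criterion]\label{thm:criterion}
Let $\wt N\to N$ be a regular covering of a smooth $4$-manifold, with deck group $\Gamma$. Let $K=K_1\sqcup\dots\sqcup K_k$ be a union of disc-like capped gropes of one shape with $d\ge3$ leaves, properly immersed in $N$. Choose a lift of $K$, and let $S\subseteq\Gamma$ be the set of labels of its double points. Suppose that some nonempty finite set $F\subseteq\Gamma$ satisfies
\begin{equation}\label{eq:folner}
|F\cap Fs|>\tfrac{2}{d}\,|F|\qquad\text{for all }s\in S.
\end{equation}
Then every neighbourhood of $K$ contains framed immersed discs $D_1,\dots,D_k$, with the same framed boundaries as $K_1,\dots,K_k$, such that all the lifts of all the $D_i$ together form a link map into $\wt N$.
\end{theorem}

The constant $2/d$ does not depend on the genera of the stages or on the number of double points. An application to nonamenable groups is given in Corollary~\ref{cor:union}.

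\section{Local rules: an outline of the proof of Theorem~\ref{thm:criterion}}

A capped grope can be split into branches that have $d$ caps each. Any one cap suffices to surger its branch away, and the other caps of that branch are then discarded. So we would obtain embedded discs if every branch could select a cap in such a way that no two selected caps meet.

Following Krushkal and Quinn \cite{KQ}, we split repeatedly. After $r$ further splittings, each branch determines a ball of radius $r$ in a $d$-regular tree whose vertices stand for branches and whose edges stand for double points. To select caps is to let each vertex point along one of its edges, with no edge used from both ends. This amounts to an orientation without sinks. Such an orientation is easy to find on any one tree. The difficulty is that the choice at a vertex must be computed from a ball of bounded radius. Without further information this is impossible, as is known in distributed computing \cite{Brandt} and in Borel combinatorics \cite{Marks}.

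Our further information is that the labels colour the vertices by elements of $\Gamma$. As in \cite{KQ}, two nearby vertices of equal colour are useful. The intersections along the path between them can be traded for intersections between two sheets of the same lift, and a link map allows these. In a group of subexponential growth every large ball in the tree contains such a pair. In an amenable group of exponential growth the colouring may be injective, and this case needs a new argument.

We let the translates of $F$ vote. Where the colouring is injective, each translate cuts out finite subtrees, and it votes to orient each of them away from a root. A translate casts at most one vote towards any given vertex. Condition~\eqref{eq:folner} says that each edge receives so many votes that the majority orientation cannot have a sink there. The count behind this is a local version of the fact that an invariant random forest in an amenable group has expected degree at most two \cite{BLPS}.

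Every remaining sink is therefore close to a repeated colour. We remove sinks by reversing short paths, in the spirit of the augmenting path method of \cite{EL}, until each survivor has a large ball to itself. Each survivor is then removed using the repeated colour in its own ball.

\section{A guide through the paper}

Part~\ref{part:gropes} describes three standard operations on capped gropes and the trees that splitting produces. Part~\ref{part:rules} is purely combinatorial. It contains the vote and the proof of the Planning Theorem~\ref{thm:plan}, and it can be read independently of Part~\ref{part:gropes}. Part~\ref{part:applications} combines the two to prove the results stated above, and ends with examples.

\subsection*{Assumptions and conventions}
Except in Corollary~\ref{cor:main}, manifolds and maps are smooth. Coverings need not be connected, and deck groups act on the left. We use amenability only through F{\o}lner's condition \cite{Fol}: for every finite $S\subseteq\Gamma$ and every $\varepsilon>0$ there is a nonempty finite $F\subseteq\Gamma$ with $|F\cap Fs|>(1-\varepsilon)|F|$ for all $s\in S$.

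\part{Capped gropes}\label{part:gropes}

The operations in this part come from \cite{FQ,Kr,KQ}. We describe them in the form we need, keeping track of all double points and labels.

\section{Shapes, branches, and labels}\label{sec:gropes}

A \emph{shape} is a rooted planar binary tree. Write $\bullet$ for the shape with one leaf, and $(t',t'')$ for the shape whose root has subtrees $t'$ and $t''$.

A capped grope of shape $\bullet$ is a disc, called a \emph{cap}. A capped grope of shape $(t',t'')$ starts with a compact connected oriented surface of positive genus with one boundary circle, called its \emph{bottom stage}, and a standard symplectic basis of curves $a_i,b_i$. A capped grope of shape $t'$ is attached along each $a_i$, and one of shape $t''$ along each $b_i$. The surfaces other than the caps are the \emph{stages}, and their union is the \emph{body}. Height $1.5$ means shape $((\bullet,\bullet),\bullet)$.

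Number the leaves of the shape $1,\dots,d$. Each cap corresponds to a leaf, whose number we call the \emph{port} of the cap. A \emph{branch} is a pair $a_i,b_i$ in the bottom stage, together with everything attached to it. The grope is \emph{dyadic} if all stages above the bottom have genus one. In that case each branch has exactly one cap for each port.

A capped grope is contractible. It has a standard four-dimensional thickening, obtained from a model in $\R^3$ by taking the product with an interval \cite[Section~2.1]{FQ}. In this thickening everything attached along a basis curve is \emph{framed}: it has disjoint parallel copies, attached along parallel copies of that curve. A \emph{proper immersion} of a union $K$ of capped gropes in $N$ is an immersion of the thickening that sends the attaching region to $\partial N$ and is injective except for finitely many plumbings among the caps.

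Let $H(K)\subseteq K$ be the set of preimages of double points. We call its elements \emph{marked points}. Each $h\in H(K)$ has a \emph{partner} $h^*\ne h$ with the same image in $N$. The corresponding plumbing takes place over small \emph{marked discs} $\Delta_h$ and $\Delta_{h^*}$ in the caps.

Fix a lift of the thickening of $K$ to $\wt N$, and write $\wt x$ for the image of a point $x$ under it. The \emph{label} $\gamma(h)\in\Gamma$ is defined by
\[
\wt h=\gamma(h)\,\wt{h^*}.
\]
Thus $\gamma(h^*)=\gamma(h)^{-1}$. We also call $\gamma(h)$ the label \emph{from} the sheet containing $h$ \emph{to} the sheet containing $h^*$. Anything constructed inside the thickening inherits a lift. Distinct parallel copies of $\Delta_h$ are disjoint. Each of them meets each parallel copy of $\Delta_{h^*}$ in one point, with label $\gamma(h)$.

\section{Splitting}

We recall the splitting move of \cite{Kr,KQ}. Let $a,b$ be a basis pair in a stage $Z$, with capped gropes $A$ and $B$ attached along $a$ and $b$ respectively. Let $\alpha$ be a properly embedded separating arc in the bottom surface of $A$, where this means $A$ itself if $A$ is a cap. We require that $\alpha$ start at the point $a\cap b$ and miss all basis curves and marked discs of that surface.

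Add a tube to $Z$ along $\alpha$. This cuts $A$ into two pieces $A_1,A_2$. Take parallel copies $B_1,B_2$ of $B$, attached on either side of the foot of the tube at $a\cap b$. In the tubed surface, the pair $(A,B)$ is replaced by the two pairs $(A_1,B_1)$ and $(A_2,B_2)$. The result is again a capped grope. It lies in the old thickening and has the same framed boundary. It meets the plumbing regions only in parallel copies of the old marked discs.

\begin{lemma}[Splitting]\label{lem:split}
Let $K$ be a properly immersed union of capped gropes of shape $t\neq\bullet$, each of whose caps contains a marked point. Then the thickening of $K$ contains a union $K'$ of dyadic capped gropes of shape $t$, properly immersed in $N$ and with the same framed boundary, and there is a map $p\colon H(K')\to H(K)$ with the following properties.
\begin{enumerate}[label=\textup{(S-\arabic*)}]
\item\label{S1} The map $p$ preserves ports and labels, and $p(h^*)=p(h)^*$.
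\item\label{S2} The marked points on one branch of $K'$ are sent to one branch of $K$.
\item\label{S3} The map $p$ is constant on the marked points of each cap of $K'$.
\item\label{S4} Every cap of $K'$ contains a marked point.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the thickening of $K$, before plumbing. During the proof, a marked disc means a parallel copy of one of the original discs $\Delta_h$.

Call a capped grope \emph{pure} if it is a cap with exactly one marked disc, or if its bottom stage has genus one and both attached gropes are pure. Call it \emph{sorted} if it is a cap with at least one marked disc, or if all the gropes attached to its bottom stage are pure. Both properties pass to parallel copies.

We claim that a capped grope with a marked disc on every cap can be made sorted by splitting moves. We use induction on the shape. For a cap there is nothing to do. Otherwise consider one basis pair of the bottom stage. By induction we may assume that the attached gropes $A$ and $B$ are sorted.

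If $A$ is not pure, split along an arc that cuts off one marked disc when $A$ is a cap, or one basis pair when it is not. This replaces $A$ by a pure grope and a sorted grope with one fewer marked disc or basis pair, each paired with a copy of $B$. Repeat until all the pieces of $A$ are pure. Then treat each copy of $B$ in the same way. This second series of moves copies only pure gropes, so at the end every attached grope is pure. Doing this for each basis pair proves the claim.

Apply the claim to each component of $K$, and call the result $K'$. It is dyadic, and each of its caps contains exactly one marked disc. After plumbing, its double points are the intersections of copies of $\Delta_h$ with copies of $\Delta_{h^*}$. Let $p$ send the marked points in a copy of $\Delta_h$ to $h$. Then \ref{S1} and \ref{S3} hold. Property \ref{S2} holds because each move takes place within one branch. No move discards a marked disc, so every $\Delta_{h^*}$ has a copy in $K'$. This gives \ref{S4}.
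\end{proof}

By \ref{S4} the lemma can be applied again. We obtain a sequence
\[
K^{(0)}=K',\qquad K^{(i+1)}=(K^{(i)})',
\]
of dyadic unions. All of them have the same framed boundary, and all their labels are labels of $K$.

\section{Trees over a grope}

A \emph{ported tree} is a tree $T$ in which every vertex has degree $d$, with the half-edges at each vertex numbered by the ports $1,\dots,d$. Write $B(v,r)$ for the subtree spanned by the vertices at distance at most $r$ from $v$.

\begin{definition}
A \emph{tree over} $K^{(i)}$ is a ported tree together with a branch $\beta(v)$ of $K^{(i)}$ for each vertex $v$ and a marked point of $K^{(i)}$ for each half-edge, such that:
\begin{enumerate}[label=\textup{(T-\arabic*)}]
\item the half-edge at $v$ with port $\sigma$ is given a marked point on the cap of $\beta(v)$ with port $\sigma$;
\item the two halves of each edge are given partner points.
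\end{enumerate}
\end{definition}

These assignments need not be injective. By \ref{S1} and \ref{S2}, applying $p$ turns a tree over $K^{(i+1)}$ into a tree over $K^{(i)}$. In particular, every tree over $K^{(r)}$ is also a tree over $K^{(0)}$.

\begin{lemma}[Tree Lemma]\label{lem:tree}
Let $r\ge0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every marked point of $K^{(r)}$ is assigned to a half-edge in some tree over $K^{(r)}$.
\item In a tree over $K^{(r)}$, the branch at a vertex $v$ determines the rooted ball $B(v,r)$ up to isomorphism, together with its ports and its assignment of branches and marked points of $K^{(0)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), start with one edge that carries the given point and its partner, and grow the tree outwards. At each unfilled port choose a marked point on the required cap, using \ref{S4}. The partner of that point specifies the branch and the port at the other end of the new edge.

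For (b), use induction on $r$. The case $r=0$ is trivial. By \ref{S3}, the branch of $K^{(r)}$ at $v$ determines the marked point of $K^{(r-1)}$ on each half-edge at $v$. It therefore determines their partners. These give the ports at the far ends of the edges, and the branches of $K^{(r-1)}$ at the neighbours of $v$. By induction they determine the balls of radius $r-1$ about those neighbours. Together with the edges at $v$, these balls cover $B(v,r)$.
\end{proof}

\section{Collapsing and relaying}\label{sec:relay}

Let $C$ be a framed disc attached along a basis curve of a stage of genus one. Discard whatever is attached along the dual curve, and surger the stage using two parallel copies of $C$. The stage becomes a framed disc with the same framed boundary. We can now repeat this with the stage below. We call the process \emph{collapsing along $C$}.

The resulting disc is made of parallel copies of $C$ and of pieces of stages. Its double points are therefore parallel copies of double points of $C$, with the same labels.

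The second operation is a form of the contraction and push-off move \cite[Section~2.3]{FQ}. It uses a pair of dual discs to pass intersections from one side to the other.

\begin{lemma}[Relay]\label{lem:relay}
Let $A^-$ and $A^+$ be framed embedded discs attached along a basis pair of a stage $Z$. Suppose that their interiors are disjoint from each other and from the body. Let $P_1,\dots,P_a$ be the local sheets of other framed discs that cross $A^-$, and let $Q_1,\dots,Q_b$ be those that cross $A^+$.

Then the $P_i$ can be modified near $A^-\cup A^+$, preserving their framings, so that they miss $A^-$, $A^+$, and the body. The only new double points are two between each $P_i$ and each $Q_j$. If the label from $P_i$ to $A^-$ was $g$ and the label from $A^+$ to $Q_j$ is $g'$, then the new labels from $P_i$ to $Q_j$ are $gg'$.
\end{lemma}

\begin{proof}
Restrict a small normal circle bundle of $Z$ to a parallel copy of $\partial A^+$ in $Z$. This is a torus that misses the body and $A^+$, and meets $A^-$ in one point. Surger it using two parallel copies of $A^+$. We obtain an embedded framed sphere that still misses the body and $A^+$. It meets $A^-$ once, meets each $Q_j$ twice, and misses all the other sheets.

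Different parallel copies of $\partial A^+$ give disjoint spheres. Take one for each $P_i$, and tube $P_i$ into it along an arc in $A^-$. Choose the arcs to be disjoint. This removes the intersections with $A^-$, and creates exactly the double points in the statement. The framings are preserved because the spheres are framed.

The construction takes place in a regular neighbourhood $U$ of $A^-\cup A^+$. This is contractible, since the two discs meet in one boundary point. The preferred lift of $P_i$ is modified in the lift of $U$ that contains the $g$-translates of the preferred lifts of $A^\pm$. The sheet over $Q_j$ in that lift of $U$ is the $gg'$-translate of the preferred lift of $Q_j$.
\end{proof}

\part{Local rules on trees}\label{part:rules}

Throughout this part, fix an integer $d\ge3$, a group $\Gamma$, a finite subset $S=S^{-1}$ of $\Gamma$, and a nonempty finite set $F\subseteq\Gamma$ satisfying \eqref{eq:folner}. Put $m=|F|$.

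\section{Decorated trees and plans}

A \emph{decorated tree} is a ported tree with a \emph{reference direction} on each edge and a label $\gamma(v,w)\in S$ for each ordered pair of adjacent vertices, where $\gamma(w,v)=\gamma(v,w)^{-1}$. A \emph{colouring} is a function $c$ from the vertices to $\Gamma$ such that
\[
c(w)=c(v)\gamma(v,w)
\]
for adjacent $v,w$. It exists and is unique up to left translation. In particular, whether two vertices have equal colours does not depend on the choice of $c$.

A \emph{rule} assigns some data to each vertex of each decorated tree. It is \emph{local} if there is an $r$ such that the data at $v$ depend only on the isomorphism class of the rooted decorated ball $B(v,r)$. Suppose that we modify the output of a local rule, and that the new data at $v$ depend only on the decoration and the old data within a bounded distance of $v$. Then the new rule is local too.

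A vertex $s$ can make choices locally in the following way. It names each vertex by the sequence of ports through which the geodesic from $s$ leaves successive vertices. Among finitely many candidate vertices, or ordered pairs of vertices, it takes the lexicographically \emph{first}.

\begin{definition}\label{def:plan}
A \emph{plan} on a decorated tree consists of a family of directed geodesic paths of positive length, called \emph{bridges}, and a choice of an incident edge at each vertex that is not on a bridge, called its \emph{pointer}. We require the following.
\begin{enumerate}[label=\textup{(P-\arabic*)}]
\item\label{P1} Distinct bridges have no common vertex.
\item\label{P2} The two ends of each bridge have equal colours.
\item\label{P3} No edge is the pointer of both of its ends.
\end{enumerate}
\end{definition}

The data of a plan at $v$ are the pointer of $v$, or the bridge that contains $v$.

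\begin{theorem}[Planning]\label{thm:plan}
There is a local rule that gives every decorated tree a plan whose bridges have length at most $2m$.
\end{theorem}

We approach a plan through partial ones. A \emph{pointer system} assigns a pointer to some of the vertices, subject to \ref{P3}. The vertices without a pointer are its \emph{sinks}.

\section{The vote}

\begin{lemma}[F{\o}lner Vote]\label{lem:vote}
There is a local rule that gives every decorated tree a pointer system with the following property. For every sink $s$, the ball $B(s,m)$ contains two distinct vertices of equal colour.
\end{lemma}

\begin{proof}
Fix a total order on $F$, and choose a colouring $c$. For $g\in\Gamma$, let $T_g$ be the subforest spanned by the vertices with colour in $gF$. Call a component $C$ of $T_g$ \emph{simple} if $c$ is injective on it. The \emph{root} of a simple component is its vertex $u$ for which $g^{-1}c(u)\in F$ is least.

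For each simple component of $T_g$, the element $g$ casts one vote on each edge of that component, in favour of the direction away from the root. Orient each edge of the tree by the majority of the votes cast on it. In case of a tie, including the case of no votes, use the reference direction. The pointer of a vertex is its outgoing edge with least port, if it has an outgoing edge. This is a pointer system.

Replacing $c$ by $xc$ only renames the voter $g$ as $xg$, so the outcome does not depend on $c$. To check locality, let $C$ be a component of $T_g$ that contains $v$. If $C$ has a vertex at distance $m$ from $v$, then $C\cap B(v,m)$ has more than $m$ vertices, and so it contains a repeated colour. Otherwise $C$ lies in $B(v,m-1)$. In both cases $B(v,m)$ determines whether $C$ is simple, and it determines the root if so. Hence the rule is local.

Now suppose that $c$ is injective on $B(v,m)$. We must show that $v$ is not a sink. By the previous paragraph, every component through $v$ of every $T_g$ is simple.

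Let $w$ be a neighbour of $v$, and put $s=\gamma(v,w)$. The voters on the edge $vw$ are the elements $g=c(v)f^{-1}$ with $f\in F$ and $fs\in F$. By \eqref{eq:folner} there are more than $2m/d$ of them. If the edge is oriented towards $v$, then at least half of these, and so more than $m/d$, voted towards $v$. If $v$ were a sink, the $d$ edges at $v$ would together carry more than $m$ votes towards $v$.

However, there are exactly $m$ elements $g$ with $c(v)\in gF$. Each of them votes towards $v$ on at most one edge, namely the edge that joins $v$ to its parent in the rooted component. So there are at most $m$ such votes, and $v$ is not a sink.
\end{proof}

\section{Separating the sinks}

A sink $s$ \emph{owns} the ball $B(s,\rho)$ if every other vertex in the ball points along the first edge of its geodesic to $s$. Following the pointers from any vertex of an owned ball leads to its owner and stops there. Therefore balls owned by different sinks are disjoint, whatever their radii.

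\begin{lemma}[Sink Separation]\label{lem:separate}
Let $\rho\ge0$. A pointer system given by a local rule can be replaced by another, also given by a local rule, so that no new sinks are created and every remaining sink $s$ owns $B(s,\rho)$.
\end{lemma}

\begin{proof}
The case $\rho=0$ is trivial. Suppose that every sink owns its ball of radius $\rho$. We will increase the radius to $\rho+1$.

An \emph{exit} of a sink $s$ is an ordered pair $(v,w)$ of adjacent vertices, at distances $\rho$ and $\rho+1$ from $s$, such that $w$ does not point along the edge $vw$. The vertex $v$ does not point along this edge either. If $s$ has no exit, then it owns $B(s,\rho+1)$.

The sink $s$ \emph{escapes} through the exit $(v,w)$ as follows. Each vertex on the geodesic from $s$ to $v$, other than $v$, is made to point to the next vertex, and $v$ is made to point to $w$. This changes pointers only in $B(s,\rho)$. It gives $s$ a pointer and creates no sink.

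Several sinks can escape at once, provided that no two of them use the same edge as an exit. Indeed, their balls are disjoint. Each edge of one of the geodesics is now used only by its end nearer to the former sink. On an exit $(v,w)$ of $s$, the vertex $w$ did not point to $v$ before. Since $v$ lies in the ball of $s$, the vertex $w$ can point to $v$ afterwards only if another sink escapes through $(w,v)$. So \ref{P3} is preserved.

We carry out two rounds of escapes.

\emph{First round.} Every sink that has an exit $(v,w)$ with reference direction from $v$ to $w$ escapes through its first such exit. Two sinks cannot use the same edge, because they would use it in opposite directions. The remaining sinks still own their balls of radius $\rho$.

\emph{Second round.} Every remaining sink that now has an exit escapes through its first exit. Suppose that two of these sinks, $s$ and $s'$, had exits $(v,w)$ and $(w,v)$. Then $v\in B(s,\rho)$ and $w\in B(s',\rho)$, so neither vertex was changed in the first round. Both exits were therefore present before that round. One of them agrees with the reference direction, and the corresponding sink would already have escaped. This contradiction shows that the second round is also allowed.

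A sink that survives both rounds had no exit at the start of the second, so it owned its ball of radius $\rho+1$ at that time. This ball is disjoint from the balls in which the second round made changes. So the sink still owns it. Each round inspects only a bounded neighbourhood of a vertex, and hence the new rule is local.
\end{proof}

\section{Proof of the Planning Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:plan}]
Apply Lemma~\ref{lem:vote}, and then Lemma~\ref{lem:separate} with $\rho=m$. Every remaining sink $s$ was a sink after the vote. So the ball $B(s,m)$, which $s$ owns, contains an ordered pair of distinct vertices of equal colour.

Take the first such pair, and declare the geodesic between them to be a bridge. It lies in $B(s,m)$ and has length at most $2m$. Delete the pointers of its vertices. If $s$ is not on the bridge, consider the geodesic from $s$ to the nearest vertex of the bridge. Make each vertex of this geodesic, except the last, point to the next one.

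Every vertex now has a pointer or lies on a bridge. The owned balls are disjoint, which gives \ref{P1}, and \ref{P2} holds by construction. Each new pointer leads to a vertex that either points further along the same geodesic or has no pointer, so \ref{P3} holds. This last modification is local as well.
\end{proof}

\part{Examples and applications}\label{part:applications}

\section{Amenability implies disc embedding}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We may replace $N$ by the given neighbourhood of $K$.

\smallskip
\emph{Step 1. Preparation.}
Replace the covering by $\wt N\times\Z/k$, with deck group $\Gamma\times\Z/k$, and lift $K_i$ into $\wt N\times\{i\}$. The set $F\times\Z/k$ satisfies \eqref{eq:folner} for the new labels. A double point now has trivial label exactly when both sheets belong to the same component and its old label is trivial. So it suffices to construct discs all of whose double points have trivial label. We rename the new group, label set, and finite set as $\Gamma$, $S$, and $F$.

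Perform a small finger move on each cap that has no marked point. This adds double points with label $1$. Since $d\ge3$, we may add $1$ to $S$ without violating \eqref{eq:folner}.

\smallskip
\emph{Step 2. Each branch receives a role.}
Take the local rule from the Planning Theorem~\ref{thm:plan}, and let $r\ge2m$ be a radius from which it can be computed. Use the Splitting Lemma~\ref{lem:split} to construct $K^{(0)},\dots,K^{(r)}$. Order the two sheets at each double point of $K^{(0)}$ arbitrarily. These orderings and the labels decorate every tree over $K^{(0)}$, and hence every tree over $K^{(r)}$. Each such tree therefore has a plan.

Define the \emph{role} of a vertex $v$ as follows. If $v$ has a pointer, its role is the port of the pointer. Otherwise $v=v_j$ lies on a bridge $v_0,\dots,v_n$, and its role consists of:
\begin{itemize}
\item its \emph{position} $j$;
\item its \emph{offset} $\eta=c(v_0)^{-1}c(v_j)\in\Gamma$;
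\item its \emph{backward} port, leading to $v_{j-1}$, if $j>0$;
\item its \emph{forward} port, leading to $v_{j+1}$, if $j<n$.
\end{itemize}
By the Tree Lemma~\ref{lem:tree}, every branch of $K^{(r)}$ occurs in some tree, and the role of a vertex depends only on its branch. So every branch $\beta$ has a well-defined role.

Call a cap \emph{active} if its port occurs in the role of its branch. Call a branch \emph{interior} if it has both a backward and a forward cap. A branch that has a position but is not interior comes from an end of a bridge. By \ref{P2} its offset is $1$.

We claim that active caps meet only in the following way.
\begin{itemize}
\item[$(*)$] Every double point of the active caps is an intersection of the forward cap of a branch $\beta$ with the backward cap of a branch $\beta'$, where $\pos\beta'=\pos\beta+1$. Its label from $\beta$ to $\beta'$ is $\eta(\beta)^{-1}\eta(\beta')$.
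\end{itemize}
To see this, realise the double point as an edge of a tree over $K^{(r)}$, using Lemma~\ref{lem:tree}(a). At each end, this edge is the pointer or an edge of the bridge through that end. It is not the pointer at both ends, by \ref{P3}. So it is an edge of a bridge, and both of its ends lie on that bridge. By \ref{P1} they lie on no other. The formula for the label follows from the definition of the colouring and \ref{S1}.

\smallskip
\emph{Step 3. Discarding the inactive caps.}
Suppose that $\beta$ has one active cap. Collapse along it until we have a framed disc attached to one of the two basis curves of $\beta$ in the bottom stage. Discard everything attached to the other curve.

Suppose instead that $\beta$ is interior. Let $Z_\beta$ be the highest stage that lies below both active caps. It may be the bottom stage. Collapse along the two active caps to obtain framed discs $A^-_\beta$ and $A^+_\beta$ attached along a basis pair of $Z_\beta$. Keep the stages below $Z_\beta$, and discard the rest of the branch.

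Call the resulting discs forward or backward according to the caps they came from. They miss the remaining body, and they still satisfy $(*)$. In particular, the discs that came from pointers are embedded and meet no other disc.

\smallskip
\emph{Step 4. Relaying along the bridges.}
We arrange the following for $j=1,2,\dots,2m$ in turn.
\begin{itemize}
\item[$(*_j)$] Each interior branch in position less than $j$ has been replaced by an embedded framed disc, attached to one of its basis curves in the bottom stage and meeting no other disc. Every double point joins the forward disc of a branch $\beta$ to the backward disc of a branch $\beta'$, with label $\eta(\beta)^{-1}\eta(\beta')$. Moreover, either
\[
\pos\beta'=\pos\beta+1>j,\qquad\text{or}\qquad \pos\beta=0\ \text{ and }\ \pos\beta'\le j.
\]
\end{itemize}
Statement $(*_1)$ follows from $(*)$. Assume $(*_j)$, and let $\beta$ be an interior branch in position $j$. Then $A^-_\beta$ meets only forward discs in position $0$, and $A^+_\beta$ meets only backward discs in position $j+1$. Hence the discs of all interior branches in position $j$ are embedded and have pairwise disjoint interiors.

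Apply the Relay Lemma~\ref{lem:relay} to each of these branches, in disjoint neighbourhoods. Afterwards nothing crosses $A^-_\beta$. Discard $A^+_\beta$, and collapse along $A^-_\beta$ until the disc is attached to the bottom stage.

Each new double point joins the forward disc of a branch $\beta_0$ in position $0$ to the backward disc of a branch $\beta'$ in position $j+1$. Its label is
\[
\eta(\beta_0)^{-1}\eta(\beta)\cdot\eta(\beta)^{-1}\eta(\beta')=\eta(\beta_0)^{-1}\eta(\beta').
\]
The old double points between positions $j$ and $j+1$ lay on the discs $A^+_\beta$, so they have disappeared. This proves $(*_{j+1})$.

\smallskip
\emph{Step 5. Surgery.}
Interior branches have position less than $2m$, so after $(*_{2m})$ none remain. Each branch now consists of one framed disc, attached along one of its two basis curves in the bottom stage. Every double point joins two branches of offset $1$, and so it has label $1$.

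Surger the bottom stages along these discs. We obtain framed immersed discs $D_1,\dots,D_k$ with the original framed boundaries. Their double points are parallel copies of the ones just described, so all their labels are trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be amenable, and let $N$ and $\varphi$ be as in Definition~\ref{def:good}. The core of $N$ is a properly immersed capped grope whose shape has $d=3$ leaves. Lift it to the covering associated with $\varphi$. It has finitely many labels, so F{\o}lner's condition gives a set $F$ with $|F\cap Fs|>\frac23|F|$ for every label $s$. Theorem~\ref{thm:criterion} provides a framed immersed disc, with the required framed boundary, whose lifts are pairwise disjoint. Its double point loops lie in $\ker\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Each of the three statements is a published theorem when ``amenable'' is replaced by ``good''. For (i) see \cite[Section~5.1]{FQ} and \cite{PRT}. For (ii) see \cite[Section~11.3]{FQ}, and for (iii) see \cite[Section~7.1]{FQ}. An account based on Definition~\ref{def:good} is given in \cite{DET}. Now apply Theorem~\ref{thm:main}.
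\end{proof}

\section{Examples}

\begin{example}
Bartholdi and Vir\'ag \cite{BV} proved that the Basilica group is amenable. Grigorchuk and \.Zuk \cite{GZ} had shown that it does not lie in $SG$. The paper \cite{BV} also gives a finitely presented amenable group outside $SG$. Every finitely presented group is the fundamental group of a closed $4$-manifold. So Corollary~\ref{cor:main} applies to closed manifolds that are not covered by \cite{FT,KQ}.
\end{example}

The labels in Theorem~\ref{thm:criterion} need not generate an amenable group. For instance, the next result applies to a capped grope of height $3$ whose labels are arbitrary powers of three free generators.

\begin{corollary}\label{cor:union}
The conclusion of Theorem~\ref{thm:criterion} holds whenever $S$ lies in a union of $n$ amenable subgroups of $\Gamma$ and $d>2n$.
\end{corollary}

\begin{proof}
If $\Gamma$ is finite, take $F=\Gamma$. Otherwise let the subgroups be $\Gamma_1,\dots,\Gamma_n$, and choose $\varepsilon>0$ with $(1-\varepsilon)/n>2/d$. Choose nonempty finite sets $F_i\subseteq\Gamma_i$ with $|F_i\cap F_is|>(1-\varepsilon)|F_i|$ for all $s\in S\cap\Gamma_i$. Put $q=\prod_i|F_i|$.

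Since $\Gamma$ is infinite, we can form a disjoint union $F$ consisting of $q/|F_i|$ left translates of $F_i$ for each $i$. Then $|F|=nq$, and $|F\cap Fs|>(1-\varepsilon)q$ for every $s\in S$. This gives \eqref{eq:folner}.
\end{proof}

\begin{remark}\label{rem:free}
Let $N$ be a thickened capped grope with $n$ double points. Then $\pi_1(N)$ is free on the double point loops $x_1,\dots,x_n$. If a good group contains a nonabelian free group, then $\pi_1(N)$ embeds in it. So $N$ contains a disc with null-homotopic double point loops, and it follows that every group is good. This is why a single counterexample to disc embedding excludes all groups with a nonabelian free subgroup.

Theorem~\ref{thm:criterion} does not apply to the universal covering of $N$ when every cap has a marked point. A nonempty finite set $F\subseteq\pi_1(N)$ spans a forest in the Cayley tree, so $\sum_i|F\cap Fx_i|<|F|$. Also $2n\ge d$. Hence $|F\cap Fx_i|<\frac2d|F|$ for some $i$, and \eqref{eq:folner} fails.
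\end{remark}

\end{document}
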